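\documentclass{article}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\He}{\mathbf{H}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\Zb}{\overline{Z}}
\newcommand{\Zo}{Z_{\circ}}
\newcommand{\Zob}{\overline{Z}_{\circ}}
\newcommand{\no}{\nabla_{\circ}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}

\title{On the Einstein-Hilbert action and the Yamabe invariant of contact three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

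\begin{document}

\maketitle

\begin{abstract}
Afeltra, Cheng, Malchiodi and Yang showed that the pseudohermitian Einstein-Hilbert action of the standard three-sphere increases to second order along certain deformations of the CR structure. We prove a nonlinear and global version of this fact on every closed contact three-manifold. The CR Yamabe constant has no local maximum below the value $4\pi$ of the standard sphere. It is equal to $4\pi$, and is not attained, on a $C^2$-open set of non-embeddable structures which is $C^\alpha$-dense for each $\alpha<1/2$; density fails for $\alpha>1/2$. In particular, every closed cooriented contact three-manifold has Yamabe invariant $4\pi$ and carries structures of positive Webster curvature.
\end{abstract}

\section{Introduction}\label{s:intro}

On a closed manifold of dimension $n\geq 3$, Einstein metrics are the critical points of the normalized \emph{Einstein-Hilbert action}
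$$
\tilde{\mathscr{R}}(g)=Vol_g(M)^{\frac{2-n}{n}}\int_M R_g\,dv_g .
$$
At the round sphere its second variation is non-negative in the conformal directions and negative in the transverse-traceless ones. This suggests minimizing first in each conformal class, which gives the \emph{Yamabe constant}, and then maximizing over the classes, see \cite{Ko}, \cite{Sch}. The resulting \emph{Yamabe invariant} is sensitive to the topology. It is realized by the flat metrics on $T^3$ (\cite{SY}) and by the round metric on $\R P^3$ (\cite{BrN}), and in both cases it is smaller than that of $S^3$.

\medskip

We study here the same scheme in three-dimensional pseudohermitian geometry. Throughout the paper $M$ is a closed connected three-manifold with a contact form $\theta$, and $\cJ$ is the space of smooth CR structures on $\xi=\ker\theta$ with positive Levi form. Integrals and $L^p$ norms $\|\cdot\|_p$ refer to $\theta\wedge d\theta$. If $W_{J,\theta}$ is the Webster curvature, the action and its normalized version are
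$$
\cW(J,\theta)=\int_M W_{J,\theta}\,\theta\wedge d\theta;\qquad
\tilde{\cW}(J,\theta)=\Big(\int_M\theta\wedge d\theta\Big)^{-\frac12}\cW(J,\theta).
$$
For a positive function $u$ one has
$$
\tilde{\cW}(J,u^2\theta)=\frac{\cE_J(u)}{\|u\|_4^2},\qquad
\cE_J(u):=\int_M\big(4|\nabla_b u|^2+W_{J,\theta}u^2\big),
$$
and the infimum of this quotient is the \emph{CR Yamabe constant} $\cY(J)$. By \cite{JL1} it never exceeds its value on the standard sphere $(S^3,J_0)$, which is $4\pi$. The \emph{contact Yamabe invariant}, introduced in \cite{Wu}, is
$$
\sigma(M,\xi)=\sup_{J\in\cJ}\cY(J).
$$

Afeltra, Cheng, Malchiodi and Yang proved in \cite{ACMY} that critical points of $\tilde{\cW}$ have constant Webster curvature and zero torsion. They also found that at the standard $S^3$ the second variation along a deformation $E$ of the CR structure is a positive multiple of
\begin{equation}\label{eq:ACMY}
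\sum_{m\in\mathbf{Z}}(m+4)\int_{S^3}|E^{(m)}|^2,
\end{equation}
where $E^{(m)}$ are the Fourier components of $E$ along the Hopf fibres. Thus, unlike in the Riemannian case, both signs occur. In \cite{ACMY} this is related to embeddability through the normal form of \cite{Bl}.

Little seems to be known beyond this infinitesimal statement. For embeddable structures the infimum $\cY(J)$ is attained, by the positive mass theorem of \cite{CMY1} combined with \cite{Tak}; see the survey \cite{Ch}. For the non-embeddable Rossi spheres close to $J_0$, it was shown in \cite{CMY2} that $\cY=4\pi$ and that there is no minimizer. Positivity of $\cY$ is preserved by connected sums (\cite{CCH}). Dietrich proved in \cite{D} that $\sigma$ does not decrease under handle attaching, and gave lower bounds for connected sums and non-positive lower bounds for some circle bundles. To our knowledge, $\sigma$ had been determined only for the standard contact sphere and the manifolds obtained from it by these operations. Finally, Sung and Takeuchi raised in \cite{ST} the question whether $\cY$ can take different signs on a fixed contact manifold, and toric examples were recently given in \cite{LST}.

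\medskip

Our first result shows that the increasing directions in \eqref{eq:ACMY} have a counterpart at every CR structure on every contact three-manifold, and that the gain survives minimization in the conformal class.

\begin{thm}\label{t:1}
Let $J\in\cJ$ satisfy $\cY(J)<4\pi$. Then every $C^\infty$-neighborhood of $J$ contains a structure $J'$ with $\cY(J')>\cY(J)$. In particular, if $(J,\theta)$ is critical for $\tilde{\cW}$, then $J$ is a local maximum of $\cY$ if and only if $(M,J)$ is the standard sphere.
\end{thm}

The main theorem says that the upper bound $4\pi$ is always reached, and on a large set.

\begin{thm}\label{t:2}
Let $J\in\cJ$, $0\leq\alpha<\frac12$, $1\leq p<2$ and $\Lambda>0$. Every $C^\alpha$-neighborhood of $J$ contains a non-empty $C^2$-open subset of $\cJ$ whose elements $J'$ satisfy
\begin{equation}\label{eq:main}
\cE_{J'}(u)\geq 4\pi\|u\|_4^2+\Lambda\|u\|_p^2\qquad\hbox{for all }u\in C^\infty(M).
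\end{equation}
For these structures $\cY(J')=4\pi$, and the infimum is not attained.
\end{thm}

\begin{rem}
By the results of \cite{CMY1} and \cite{Tak} recalled above, none of the structures $J'$ in Theorem \ref{t:2} is embeddable. The behavior found in \cite{CMY2} for Rossi spheres therefore occurs on every contact three-manifold, and in a stable way.
\end{rem}

Here $C^\alpha$ is the ordinary H\"older topology. We can then describe the whole range of $\cY$ and show that the exponent $\frac12$ cannot be raised.

\begin{thm}\label{t:3}
For every closed cooriented contact three-manifold $(M,\xi)$ the following properties hold.
\begin{itemize}
\item[(i)] $\sigma(M,\xi)=4\pi$, and the supremum is attained.
\item[(ii)] If $\alpha<\frac12$, then $\cY$ takes all the values in $(-\infty,4\pi]$ on each non-empty $C^\alpha$-open subset of $\cJ$. In particular, $\xi$ carries pseudohermitian structures of constant positive, zero and negative Webster curvature.
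\item[(iii)] If $\alpha>\frac12$, then $\cY$ is upper semicontinuous in the $C^\alpha$ topology, and Theorem \ref{t:2} fails at every $J$ with $\cY(J)<4\pi$.
\end{itemize}
\end{thm}

Hence positive Webster curvature puts no restriction on $M$ or on $\xi$, which may for instance be overtwisted. We do not decide the case $\alpha=\frac12$. Our construction is also limited to dimension three, where CR structures are subject to no integrability condition.

\medskip

The proofs start from an exact formula for the action of a deformed structure, of which \eqref{eq:ACMY} is the quadratic part on $S^3$. We use deformations made of many small, almost CR-holomorphic bumps at a scale $\delta$. On larger scales they act on $\cE_J$ like a positive potential, which can be made as large as we wish. This is in the spirit of Lohkamp's local deformations \cite{Loh}, which \emph{decrease} Riemannian curvature, and of the potential appearing in the homogenization result of \cite{CM}. It already gives $\sigma=4\pi$.

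To reach the value $4\pi$ exactly, one must also control functions concentrating at scales much smaller than $\delta$. Here we use the fact that the homogeneous dimension is four. As in \cite{BN}, the potential then contributes a logarithmic factor, and this dominates the effect of the bumps near the concentration point. Sobolev inequalities with the sharp constant and a lower-order term go back to \cite{HV}; see \cite{TZ} for CR manifolds. In \eqref{eq:main} no term is added to the conformally invariant energy.

\medskip

Section \ref{s:prel} fixes the notation and lists the analytic results that we need. In Section \ref{s:def} we compute the effect of a finite deformation and construct the oscillating ones. The three theorems are proved in Section \ref{s:proofs}.

\section{Some background material}\label{s:prel}

We refer to \cite{Lee} for pseudohermitian geometry. Let $T$ be the Reeb field of $\theta$ and let $J\in\cJ$. A \emph{unitary frame} is a local vector field $Z$ of type $(1,0)$ with $d\theta(Z,\Zb)=i$. If $\{\theta,\theta^1,\theta^{\bar1}\}$ is dual to $\{T,Z,\Zb\}$, the connection form $\omega$, the torsion $A=A_{11}$ and the Webster curvature are determined by
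$$
d\theta^1=\theta^1\wedge\omega+\bar A\,\theta\wedge\theta^{\bar1};\qquad \omega+\bar\omega=0;\qquad W=d\omega(Z,\Zb).
$$
For real $u$ we have $|\nabla_bu|^2=2|Zu|^2$, so $|Zu|$ is globally defined. We attach to the frame a complex function $a$ and a real function $b$ by
$$
a=\omega(Z);\qquad ib=\omega(T).
$$
The structure equations then read
\begin{equation}\label{eq:comm}
[Z,\Zb]=-iT+\bar aZ-a\Zb;\qquad [T,Z]=ibZ-A\Zb .
\end{equation}
If $Z$ is replaced by $e^{i\gamma}Z$, with $\gamma$ real, then
\begin{equation}\label{eq:phase}
a\mapsto e^{i\gamma}(a+iZ\gamma);\qquad b\mapsto b+T\gamma .
\end{equation}

\begin{lem}\label{l:frame}
We have $a=\dv Z$, and every imaginary one-form $\eta$ satisfies
\begin{equation}\label{eq:deta}
d\eta(Z,\Zb)=-2\re\dv\big(\overline{\eta(Z)}\,Z\big)+i\eta(T).
\end{equation}
If $u$ is real and compactly supported in the domain of $Z$, then
\begin{equation}\label{eq:Eframe}
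\cE_J(u)=\int\big(8|Zu|^2+4u\re(\bar a\,Zu)-bu^2\big).
\end{equation}
\end{lem}

\begin{proof}
The volume form is $i\theta\wedge\theta^1\wedge\theta^{\bar1}$, so $\dv Z=-\theta([Z,T])-\theta^{\bar1}([Z,\Zb])=a$. If $s=\eta(Z)$, then $\eta(\Zb)=-\bar s$ and \eqref{eq:comm} gives
$$
d\eta(Z,\Zb)=-Z\bar s-\Zb s+i\eta(T)-\bar as-a\bar s,
$$
which is \eqref{eq:deta}. For $\eta=\omega$ we get $W=-2\re\dv(\bar aZ)-b$, and \eqref{eq:Eframe} follows by integrating by parts.
\end{proof}

The Heisenberg group $\He$ is $\C\times\R$ with the product $(z,t)(z',t')=(z+z',t+t'+\im z\bar z')$ and the left-invariant structure
$$
\theta_\circ=dt+\tfrac i2(z\,d\bar z-\bar z\,dz);\qquad \Zo=\partial_z+\tfrac i2\bar z\,\partial_t;\qquad T=\partial_t .
$$
Here $a=b=A=0$, and the function $w=t+\frac i2|z|^2$ satisfies $\Zob w=0$, $\Zo w=i\bar z$. We write $\rho$ for the Carnot-Carath\'eodory distance from the origin, $B_r(y)$ for the corresponding balls, and $B_r=B_r(0)$. The symbol $\no^j$ stands for all products of $j$ factors $\Zo$ or $\Zob$.

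A \emph{bubble} of center $y$ and scale $r$ is a real multiple of the left translate by $y$ of $r|w+ir^2|^{-1}$. Since $\Zob\Zob|w+ir^2|^2=0$, every bubble $U$ satisfies
\begin{equation}\label{eq:bubble}
3(\Zob U)^2-U\,\Zob\Zob U=0 .
\end{equation}
We will use the following known results.

\begin{pro}\label{p:known}
\begin{itemize}
\item[(i)] {\rm(\cite{JL1})} For $J\in\cJ$ one has $\cY(J)\leq4\pi$. If the inequality is strict, $\cY(J)$ is attained by a smooth positive function.
\item[(ii)] {\rm(\cite{JL2})} Let $f$ belong to the completion of $C_c^\infty(\He;\R)$ in the norm $\|\Zo f\|_2$. Then $8\|\Zo f\|_2^2\geq4\pi\|f\|_4^2$, with equality exactly for bubbles.
\item[(iii)] {\rm(\cite{Loi}, after \cite{BE})} There is $\kappa>0$ such that, for $f$ as in (ii),
$$
8\|\Zo f\|_2^2-4\pi\|f\|_4^2\geq2\kappa\inf\big\{\|\Zo(f-U)\|_2^2\;:\;U\hbox{ is a bubble}\big\}.
$$
\item[(iv)] {\rm(Hardy's inequality, see \cite{BCG})} For $f$ as in (ii), $\|f/\rho\|_2\leq C\|\Zo f\|_2$.
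\end{itemize}
\end{pro}

Fix now $J\in\cJ$, and let $D(x,r)$ be the Carnot-Carath\'eodory balls of $(M,J,\theta)$. For small $r$ the volume of $D=D(x,r)$ is comparable to $r^4$ (\cite{NSW}). If $u_D$ denotes the average of $u$ on $D$, then by \cite{Je}
\begin{equation}\label{eq:poinc}
\int_D(u-u_D)^2\leq Cr^2\int_D|Zu|^2 .
\end{equation}
Let $S$ be the Folland-Stein space with norm $\|u\|_S^2=\int_M(8|Zu|^2+u^2)$, which embeds in $L^4$. We recall the subelliptic estimates of \cite{FS}, see also \cite[Section 5]{JL1}. The operator $(1-4\Delta_b)^{-1}$ is bounded from $L^q$ to $L^{q'}$ if $1<q<2$ and $\frac1{q'}=\frac1q-\frac12$, and from $L^q$ to a non-isotropic H\"older space $\Gamma^\beta$, $\beta>0$, if $q>2$. It is also bounded from $\Gamma^\beta$ to $\Gamma^{\beta+2}$ for non-integer $\beta>0$, and $\Gamma^\beta\subseteq C^\ell$ when $\beta>2\ell$.

For a complex number $\mu$ with $|\mu|<1$ we set $F(\mu)=(1-|\mu|^2)^{-1/2}$.

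\begin{lem}\label{l:chart}
There exist $R_0>0$ and, for each $x\in M$, a chart identifying a neighborhood of $x$ with $B_{R_0}$, $x$ with $0$ and $\theta$ with $\theta_\circ$, in which $J$ has the unitary frame
\begin{equation}\label{eq:Zchart}
Z=F(\mu)(\Zo+\mu\Zob),\qquad |\mu|\leq C\rho\leq\tfrac12 .
\end{equation}
The constant $C$ and all the derivatives of $\mu$ are bounded uniformly in $x$. In the chart the distances of $M$ and $\He$ agree up to a factor $2$, and $B_{r/2}\subseteq D(x,r)\subseteq B_{2r}$ for $r\leq R_0/2$.
\end{lem}

\begin{proof}
Cover $M$ by finitely many Darboux charts for $\theta$. Left translations preserve $\theta_\circ$, and so does $SL(2,\R)$ acting on the variable $z$. With the former we move $x$ to $0$, and with the latter we arrange $\mu(0)=0$. The maps used stay in a compact set, which gives the uniform bounds. The remaining assertions follow by decreasing $R_0$.
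\end{proof}

If $\chi_j$ are smooth real functions with $\sum\chi_j^2=1$, then
\begin{equation}\label{eq:IMS}
\sum_j|Z(\chi_ju)|^2=|Zu|^2+u^2\sum_j|Z\chi_j|^2
\end{equation}
and $\|u\|_4^2\leq\sum\|\chi_ju\|_4^2$. Taking the $\chi_j$ with small supports and applying Proposition \ref{p:known} (ii) in the above charts, we obtain for each $\varepsilon>0$
\begin{equation}\label{eq:almost}
(4\pi-\varepsilon)\|u\|_4^2\leq8\|Zu\|_2^2+C_\varepsilon\|u\|_2^2,\qquad u\in S .
\end{equation}

\section{Deformation of geometric quantities}\label{s:def}

We keep $J\in\cJ$ fixed. Every element of $\cJ$ is described by a unique tensor $\varphi\,\theta^1\otimes\Zb$ with $|\varphi|<1$. The corresponding structure $J_\varphi$ has the unitary frame and coframe
$$
Z_\varphi=F(Z+\varphi\Zb);\qquad\theta^1_\varphi=F(\theta^1-\bar\varphi\,\theta^{\bar1});\qquad F=F(\varphi).
$$
Covariant derivatives will refer to $(J,\theta)$. Thus $\varphi_{,1}$, $\varphi_{,\bar1}$, $\varphi_{,0}$ are the values of $d\varphi-2\varphi\,\omega$ on $Z$, $\Zb$, $T$. We write $\nabla_b^j$ for the horizontal covariant derivatives of order $j$, and $\cE_\varphi$ for $\cE_{J_\varphi}$. On $S^3$, a computation of the following type is carried out in \cite{CCY}.

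\begin{pro}\label{p:exact}
Set
$$
s=F_{,1}+(F\varphi)_{,\bar1};\qquad V=F^2\im\big(\bar\varphi\,(\varphi_{,0}-2A)\big).
$$
The functions attached to $Z_\varphi$ and the Webster curvature of $(J_\varphi,\theta)$ are
\begin{equation}\label{eq:ab}
a_\varphi=s+\omega(Z_\varphi);\qquad b_\varphi=b-V;\qquad W_\varphi=W+V-2\re\dv(\bar sZ_\varphi).
\end{equation}
Consequently, for every $u\in C^\infty(M)$,
\begin{equation}\label{eq:exact}
\cE_\varphi(u)=\int_M\big(8|Z_\varphi u|^2+4u\re(\bar s\,Z_\varphi u)+(W+V)u^2\big).
\end{equation}
\end{pro}

\begin{proof}
By Lemma \ref{l:frame},
$$
a_\varphi=\dv Z_\varphi=ZF+Fa+\Zb(F\varphi)+F\varphi\bar a .
$$
This is the first formula, because $(F\varphi)_{,\bar1}=\Zb(F\varphi)+2\bar aF\varphi$ and $\omega(Z_\varphi)=F(a-\varphi\bar a)$. Next, \eqref{eq:comm} and $T\varphi=\varphi_{,0}+2ib\varphi$ give
$$
[T,Z_\varphi]=\frac{TF}{F}Z_\varphi+F(ib-\varphi\bar A)Z+F(\varphi_{,0}+ib\varphi-A)\Zb .
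$$
Applying $\theta^1_\varphi$ we find
$$
ib_\varphi=\frac{TF}{F}+ib+F^2\big(\bar\varphi A-\varphi\bar A-\bar\varphi\varphi_{,0}\big),
$$
whose imaginary part is the second formula.

If $\omega_\varphi$ is the connection form of $Z_\varphi$, the form $\eta=\omega_\varphi-\omega$ therefore satisfies $\eta(Z_\varphi)=s$ and $\eta(T)=-iV$. Since $Z_\varphi\wedge\Zb_\varphi=Z\wedge\Zb$, we have $W_\varphi-W=d\eta(Z_\varphi,\Zb_\varphi)$, and the third formula follows from \eqref{eq:deta} for $J_\varphi$. The field $\bar sZ_\varphi$ does not depend on the frame, so we can integrate by parts on $M$ to get \eqref{eq:exact}.
\end{proof}

\begin{rem}
Taking $u=1$ we obtain
\begin{equation}\label{eq:action}
\cW(J_\varphi,\theta)=\cW(J,\theta)+\int_M\frac{\im\big(\bar\varphi\,(\varphi_{,0}-2A)\big)}{1-|\varphi|^2}.
\end{equation}
On the standard $S^3$, the frame $\bar z_2\partial_{z_1}-\bar z_1\partial_{z_2}$ has $A=0$ and $b=-2$. Hence $\varphi_{,0}=i(m+4)\varphi$ on the $m$-th Fourier mode, and the quadratic part of \eqref{eq:action} is \eqref{eq:ACMY}. The Rossi spheres correspond to constant $\varphi$, so they lie in a direction of increase.
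\end{rem}

For $|\varphi|\leq\frac12$ and real $u$ we will often use that
\begin{equation}\label{eq:small}
|Z_\varphi u|=\big(1+O(|\varphi|)\big)|Zu|;\qquad s=\varphi_{,\bar1}+O(|\varphi||\nabla_b\varphi|).
\end{equation}
In view of \eqref{eq:exact}, we look for deformations with $\varphi_{,\bar1}$ bounded and $\im(\bar\varphi\varphi_{,0})$ large on average. On $\He$ these come from high powers of a peak function.

\begin{lem}\label{l:bump}
Given an integer $\ell\geq0$ and $m\geq1$, there exists $\psi_0\in C_c^\infty(B_1;\C)$ such that $\psi=T^\ell\psi_0$ satisfies
$$
\sup|\Zob\psi|\leq1;\qquad\int_{\He}\im(\bar\psi\,T\psi)\geq m .
$$
\end{lem}

\begin{proof}
The function $h=(w+i)^{-1}$ satisfies $\Zob h=0$, and $|h|\leq1$ with equality only at the origin. Let $\chi\in C_c^\infty(B_1)$ be equal to $1$ near $0$, and choose $\beta<1$ larger than the maximum of $|h|$ on $\supp d\chi$. Put $\psi_0=\chi\,(h/\beta)^n$. As $n\to\infty$,
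$$
\Zob\psi=T^\ell\big((\Zob\chi)(h/\beta)^n\big)\to0\qquad\hbox{uniformly}.
$$
On a fixed neighborhood of $0$ we have $\chi=1$ and $|h|>\beta$, and there
$$
|\Zo\psi|=n(n+1)\cdots(n+\ell)\,|z|\,|h|^{\ell+1}(|h|/\beta)^n .
$$
Hence $\|\Zo\psi\|_2\to\infty$. Finally $[\Zo,\Zob]=-iT$ implies $\int\im(\bar\psi T\psi)=\|\Zo\psi\|_2^2-\|\Zob\psi\|_2^2$, so it is enough to take $n$ large.
\end{proof}

For small $\delta>0$, choose a maximal family of points $x_j\in M$ for which the balls $D(x_j,2\delta)$ are disjoint. The balls $D_j=D(x_j,4\delta)$ cover $M$. By the volume estimate they do so with multiplicity bounded independently of $\delta$, and their number is comparable to $\delta^{-4}$. In the chart centered at $x_j$, and with respect to the frame \eqref{eq:Zchart}, we set
\begin{equation}\label{eq:phid}
\varphi_\delta(z,t)=\delta\,\psi(z/\delta,t/\delta^2).
\end{equation}
These pieces are supported in the disjoint balls $D(x_j,2\delta)$. Extending by zero we get a smooth deformation tensor $\varphi_\delta$ on $M$.

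\begin{pro}\label{p:osc}
There exist $c>0$, depending only on $(M,J,\theta)$, and $K\geq1$, depending also on $\psi$, such that the following properties hold for all small $\delta$.
\begin{itemize}
\item[(i)] $|\nabla_b^i\varphi_\delta|\leq K\delta^{1-i}$ for $i=0,1,2$; $\ |(\varphi_\delta)_{,0}|\leq K\delta^{-1}$; $\ |(\varphi_\delta)_{,\bar1}|\leq2$.
\item[(ii)] Let $q=\im\big(\bar\varphi_\delta(\varphi_\delta)_{,0}\big)$, and write $q=\sum q_j$ with $q_j$ supported in $D(x_j,2\delta)$. Then $|q|\leq K$, and for all $j$ and all $u\in C^\infty(M)$
\begin{equation}\label{eq:cell}
\int q_ju^2\geq cm\int_{D_j}u^2-K\delta^2\int_{D_j}|Zu|^2 .
\end{equation}
\end{itemize}
Moreover $\|\varphi_\delta\|_{C^i}=O(\delta^{1-2i})$ as $\delta\to0$, for each integer $i\geq0$.
\end{pro}

\begin{proof}
In this proof the symbols $O(\cdot)$ and the constants $K_1,K_2$ may depend on $\psi$. In our charts the connection form is bounded with all its derivatives, and $\mu=O(\delta)$ on $B_\delta$. The upper bounds thus follow from \eqref{eq:phid} by scaling. More precisely,
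$$
(\varphi_\delta)_{,\bar1}=(\Zob\psi)(z/\delta,t/\delta^2)+O(\delta);\qquad q_j=\im(\bar\psi T\psi)(z/\delta,t/\delta^2)+O(\delta^2).
$$
For small $\delta$ we get $|(\varphi_\delta)_{,\bar1}|\leq2$, $|q_j|\leq K_1$ and $\int q_j\geq\frac m2\delta^4$. Write $u=u_{D_j}+u'$ on $D_j$. By the Cauchy-Schwarz inequality,
\begin{align*}
\int q_ju^2&\geq\frac m2\delta^4u_{D_j}^2-2K_1|u_{D_j}|\int_{D_j}|u'|-K_1\int_{D_j}(u')^2\\
&\geq\frac m4\delta^4u_{D_j}^2-K_2\int_{D_j}(u')^2 .
\end{align*}
On the other hand $\int_{D_j}u^2\leq C\delta^4u_{D_j}^2+\int_{D_j}(u')^2$, with $C$ independent of $\psi$. Now \eqref{eq:cell} follows from \eqref{eq:poinc}.
\end{proof}

Summing \eqref{eq:cell} over $j$ gives
\begin{equation}\label{eq:pot}
\int_Mqu^2\geq cm\|u\|_2^2-CK\delta^2\|Zu\|_2^2,
\end{equation}
while interpolation between the $C^0$ and $C^1$ bounds in (i) gives
\begin{equation}\label{eq:holder}
\|\varphi_\delta\|_{C^\alpha}\leq CK\delta^{1-2\alpha},\qquad0\leq\alpha\leq1 .
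\end{equation}

The last lemma of this section flattens a structure to second order at one point, by a contact diffeomorphism with compact support. We call $\mu$ the \emph{coefficient} of the structure spanned by $\Zo+\mu\Zob$.

\begin{lem}\label{l:gauge}
There exist $\varepsilon_0,C>0$ with the following property. Let a structure on $B_2$ have a smooth coefficient $\mu$ with $|\no^i\mu|\leq\varepsilon\leq\varepsilon_0$ for $i=0,1,2$. Then there is a contact diffeomorphism $\Phi$ of $\He$, compactly supported in $B_1$, with $\Phi(0)=0$ and $\|\Phi-\mathrm{id}\|_{C^3}\leq C\varepsilon$, such that the coefficient $\tilde\mu$ of the pulled-back structure satisfies
$$
|\no^i\tilde\mu|\leq C\varepsilon\rho^{2-i}\quad\hbox{on }B_2,\qquad i=0,1,2 .
$$
\end{lem}

\begin{proof}
Fix a real $\chi\in C_c^\infty(B_1)$ equal to $1$ near $0$. For $e=(e_1,e_2,e_3)\in\C^3$ let $H=\chi\re(e_1z^2+e_2z^3+e_3z^2\bar z)$, and let $\Phi$ be the time-one map of the contact vector field
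$$
HT+i(\Zob H)\Zo-i(\Zo H)\Zob .
$$
This field vanishes at $0$, and $\Phi$ depends smoothly on $e$. We have $d\Phi(\Zo)=\sigma_1\Zo+\sigma_2\Zob$, where $\sigma_1=\Zo(z\circ\Phi)$ and $\sigma_2=\Zo(\bar z\circ\Phi)$. Therefore
\begin{equation}\label{eq:mutilde}
\tilde\mu=\frac{\sigma_1\,\mu\circ\Phi-\sigma_2}{\bar\sigma_1-\bar\sigma_2\,\mu\circ\Phi}.
\end{equation}
In every $C^i$ norm, $\sigma_1=1+O(|e|)$ and $\sigma_2=-i\Zo\Zo H+O(|e|^2)$. Near the origin $\Zo\Zo H=e_1+3e_2z+e_3\bar z$.

Put $\mathbf{j}(\mu)=(\mu,\Zo\mu,\Zob\mu)(0)\in\C^3$. Since $\Phi$ fixes $0$ and preserves the contact planes, $\mathbf{j}(\tilde\mu)$ is a smooth function of $e$ and $\mathbf{j}(\mu)$ alone, and
$$
\mathbf{j}(\tilde\mu)=\mathbf{j}(\mu)+i(e_1,3e_2,e_3)+O\big(|e|^2+|\mathbf{j}(\mu)|^2\big).
$$
By the implicit function theorem there is $e=O(\varepsilon)$ for which $\mathbf{j}(\tilde\mu)=0$. Horizontal derivatives of $\mu\circ\Phi$ involve only horizontal derivatives of $\mu$, so \eqref{eq:mutilde} gives $|\no^2\tilde\mu|\leq C\varepsilon$. The other two bounds follow by integrating along minimizing horizontal curves from the origin.
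\end{proof}

\section{Proof of the theorems}\label{s:proofs}

For the first theorem we use a very small multiple of $\varphi_\delta$. The factor $T^\ell$ in Lemma \ref{l:bump} makes the first variation negligible with respect to the second.

\begin{proof}[Proof of Theorem \ref{t:1}]
Fix $\ell\geq2$. Let $\psi$ be given by Lemma \ref{l:bump}, with $m$ to be chosen, and set
$$
\tau=\delta^{2\ell};\qquad\varphi=\tau\varphi_\delta .
$$
Then $\|\varphi\|_{C^\ell}=O(\delta)$. Since $\ell$ is arbitrary, it suffices to show that $Y_\delta:=\cY(J_\varphi)>\cY(J)$ if $m$ is large and $\delta$ is small. Suppose instead that $Y_\delta\leq\cY(J)$ along a sequence $\delta\to0$.

Below, $c$ and $C$ are positive constants depending on $(M,J,\theta)$ and $\ell$, \emph{but not on $m$}. All the estimates are meant for $\delta$ small in terms of $\psi$. By Propositions \ref{p:exact} and \ref{p:osc} and by \eqref{eq:small},
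\begin{equation}\label{eq:t1small}
|\varphi|\leq\tau;\qquad|\varphi_{,\bar1}|+|s|\leq5\tau;\qquad|V|\leq\tau;\qquad|W_\varphi|\leq C .
\end{equation}
In particular $|Y_\delta|\leq C$. By Proposition \ref{p:known} (i), $Y_\delta$ is attained by a smooth $u>0$ with $\|u\|_4=1$. Denoting a quadratic form and its polarization by the same letter, we have
\begin{equation}\label{eq:EL}
\cE_\varphi(u,g)=Y_\delta\int_Mu^3g\qquad\hbox{for all }g\in S .
\end{equation}

\emph{Step 1: bounds on $u$.} From $\cE_\varphi(u)\leq\cY(J)<4\pi$, $|W_\varphi|\leq C$ and \eqref{eq:almost} we get
$$
\|u\|_S\leq C;\qquad\|u\|_2\geq c .
$$
As in \cite{Tr}, take $g=u^{1+2\epsilon}$ in \eqref{eq:EL}, with $0<\epsilon<1$. H\"older's inequality gives
$$
\frac{1+2\epsilon}{(1+\epsilon)^2}\,8\|Z_\varphi u^{1+\epsilon}\|_2^2\leq\max\{\cY(J),0\}\,\|u^{1+\epsilon}\|_4^2+C .
$$
For $\epsilon$ small in terms of $4\pi-\cY(J)$, \eqref{eq:almost} then yields $\|u\|_{4+4\epsilon}\leq C$.

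\emph{Step 2: approximation by a regular function.} Consider the map
$$
\cN(g)=(1-4\Delta_b)^{-1}\big(Y_\delta\,g^3+(1-W)g\big),
$$
where $\Delta_b$ and $W$ are those of $J$. By \eqref{eq:exact} and \eqref{eq:t1small}, $|\cE_\varphi(u,g)-\cE_J(u,g)|\leq C\tau\|g\|_S$. Hence \eqref{eq:EL} implies $\|u-\cN(u)\|_S\leq C\tau$. Since $S\subseteq L^4$, the map $\cN$ is bounded and Lipschitz on bounded subsets of $S$. Its iterates thus satisfy $\|u-\cN^n(u)\|_S\leq C_n\tau$.

We now apply the subelliptic estimates. If $4<r<6$, then $\cN$ maps bounded sets of $L^r$ to bounded sets of $L^{r'}$, where $\frac14-\frac1{r'}=3(\frac14-\frac1r)$. If $r>6$ it maps them to bounded sets of some $\Gamma^\beta$, and each further iteration raises $\beta$ by two. So there is $n$, depending only on $\epsilon$ and $\ell$, such that $g=\cN^n(u)$ satisfies
\begin{equation}\label{eq:g}
\|g\|_{C^{\ell+2}}\leq C;\qquad\|u-g\|_S\leq C\tau .
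\end{equation}

\emph{Step 3: expansion of the energy.} Since $|\varphi|^2+|\varphi||\nabla_b\varphi|=o(\tau^2)$ uniformly, \eqref{eq:exact} gives
$$
\cE_\varphi(u)=\cE_J(u)+\cL(u)+\tau^2\int_Mqu^2+o(\tau^2),
$$
where
$$
\cL(u)=\re\int_M\big(16\varphi(\Zb u)^2+4\varphi_{,\bar1}\,u\Zb u-2i\varphi\bar Au^2\big).
$$
By \eqref{eq:t1small} and \eqref{eq:g}, $|\cL(u)-\cL(g)|\leq C\tau^2$. Integrating by parts,
$$
\cL(g)=\re\int_M\varphi\,\big(12(g_{,\bar1})^2-4g\,g_{,\bar1\bar1}-2i\bar Ag^2\big),
$$
and the tensor in brackets is bounded in $C^\ell$. In the chart at $x_j$ we have
$$
\varphi=\tau\delta^{1+2\ell}\,\partial_t^\ell\big[\psi_0(z/\delta,t/\delta^2)\big].
$$
Integrating by parts $\ell$ times in $t$ and summing over $j$, we find $|\cL(g)|\leq C\tau^2\delta\sup|\psi_0|=o(\tau^2)$. Using $\cE_J(u)\geq\cY(J)$, \eqref{eq:pot} and Step 1, we conclude that
$$
Y_\delta=\cE_\varphi(u)\geq\cY(J)+\big(cm-C-o(1)\big)\tau^2 .
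$$
For $m>C/c$ this is a contradiction, and the first assertion is proved.

Let finally $(J,\theta)$ be critical, so that $A=0$ and $W$ is constant by \cite{ACMY}. If $W\leq0$ then $\cY(J)\leq0$. If $W>0$, then $M$ is a Sasakian space form and, after scaling $\theta$, it is the quotient of the standard sphere by a finite group $\Gamma$ (\cite{Tan}). In this case $\cY(J)\leq\tilde{\cW}(J,\theta)=4\pi|\Gamma|^{-1/2}$. So the first assertion applies unless $(M,J)$ is the standard sphere, which is a global maximum.
\end{proof}

For the second theorem we use $\varphi_\delta$ itself, letting $m\to\infty$ and $\delta\to0$ much faster.

\begin{proof}[Proof of Theorem \ref{t:2}]
For each integer $m\geq1$ apply Lemma \ref{l:bump} with $\ell=0$, and let $K=K_m$ be the constant of Proposition \ref{p:osc}. Choose $\delta=\delta_m$ so small that this proposition holds and
\begin{equation}\label{eq:delta}
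|\log\delta|\geq mK^2 .
\end{equation}
Then $K^N\delta^\epsilon\to0$ as $m\to\infty$, for all $N,\epsilon>0$. By \eqref{eq:holder}, the $C^2$-open sets
$$
\mathscr{U}_m=\big\{J_\varphi\;:\;\|\varphi-\varphi_\delta\|_{C^2}<\delta^2\big\}
$$
are eventually non-empty and contained in any given $C^\alpha$-neighborhood of $J$. We claim that for $m$ large \eqref{eq:main} holds on $\mathscr{U}_m$. Together with Proposition \ref{p:known} (i), this proves the theorem.

If the claim is false, along a sequence $m\to\infty$ there are $J_\varphi\in\mathscr{U}_m$ and $u\in C^\infty(M)$ with
\begin{equation}\label{eq:contra}
\|u\|_4=1;\qquad\cE_\varphi(u)<4\pi+\Lambda\|u\|_p^2 .
\end{equation}
We omit the index $m$ and pass freely to subsequences. The argument involves a small radius $R$, independent of $m$. The constants $c,C>0$ depend only on $(M,J,\theta)$, $p$ and $\Lambda$, while $C_R$ may also depend on $R$. All the estimates are meant for $m$ large in terms of $R$. By Proposition \ref{p:osc} and \eqref{eq:small}, uniformly on $M$,
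\begin{equation}\label{eq:t2small}
|\nabla_b^i\varphi|\leq CK\delta^{1-i}\quad(i=0,1,2);\qquad|s|\leq3;\qquad V=q+o(1).
\end{equation}

\emph{Step 1: concentration.} By \eqref{eq:exact}, \eqref{eq:pot}, \eqref{eq:t2small} and Young's inequality,
\begin{equation}\label{eq:coerc}
\cE_\varphi(g)\geq(8-o(1))\|Zg\|_2^2+cm\|g\|_2^2\qquad\hbox{for all }g\in C^\infty(M).
\end{equation}
Hence $\|u\|_2\to0$ and $8\|Zu\|_2^2\leq4\pi+o(1)$. We argue as in \cite{Li}. Let $\nu$ and $\nu'$ be weak limits of the measures with densities $u^4$ and $8|Zu|^2$, so that $\nu(M)=1$ and $\nu'(M)\leq4\pi$. Applying \eqref{eq:almost} to $gu$, with $g$ smooth and fixed, we find $4\pi(\int g^4d\nu)^{1/2}\leq\int g^2d\nu'$. Therefore $4\pi\,\nu(O)^{1/2}\leq\nu'(O)$ for all Borel sets $O$, and
$$
\nu(O)^{1/2}+\nu(M\setminus O)^{1/2}\leq1 .
$$
Thus $\nu$ takes only the values $0$ and $1$, and it is the Dirac mass at a point $x_\infty$.

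\emph{Step 2: localization.} Choose smooth $\chi_1,\chi_2\geq0$ with $\chi_1^2+\chi_2^2=1$, such that $\chi_1=1$ on $D(x_\infty,R/8)$ and $\supp\chi_1\subseteq D(x_\infty,R/4)$. Put $u_i=\chi_iu$. By \eqref{eq:IMS} for $Z_\varphi$,
$$
\cE_\varphi(u_1)+\cE_\varphi(u_2)\leq\cE_\varphi(u)+C_R\int_{M\setminus D(x_\infty,R/8)}(u_1^2+u_2^2).
$$
We also have $\|u\|_p^2\leq2\|u_1\|_p^2+2\|u_2\|_p^2$ and, by Step 1,
$$
1-\|u_1\|_4^2\leq1-\|u_1\|_4^4\leq2\int u_2^2u^2\leq2\|u_2\|_4^2\,\|u\|^2_{L^4(\supp\chi_2)}=o(1)\|u_2\|_4^2 .
$$
Insert these inequalities in \eqref{eq:contra}. By \eqref{eq:coerc} and \eqref{eq:almost}, $\cE_\varphi(u_2)$ dominates all the other terms containing $u_2$. So $f=u_1/\|u_1\|_4$ satisfies
\begin{equation}\label{eq:f}
\cE_\varphi(f)\leq4\pi+C_R\int_{M\setminus D(x_\infty,R/8)}f^2+2\Lambda\|f\|_p^2 .
\end{equation}
Moreover $8\|Zf\|_2^2\leq4\pi+o(1)$, and $f^4$ concentrates at $x_\infty$.

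Let $r_*>0$ be the infimum of the radii of the balls $D$ with $\int_Df^4\geq\frac12$, and choose $x_*$ with $\int_{D(x_*,2r_*)}f^4\geq\frac12$. Then $r_*\to0$ and $x_*\to x_\infty$. From now on we work in the chart of Lemma \ref{l:chart} centered at $x_*$, where $f$ is supported in $B_R$.

\emph{Step 3: choice of coordinates and frame.} With $\mu$ as in \eqref{eq:Zchart},
\begin{equation}\label{eq:Zphi}
Z_\varphi=F(\varphi)F(\mu)\big((1+\varphi\bar\mu)\Zo+(\mu+\varphi)\Zob\big).
\end{equation}
The coefficient $\mu'=(\mu+\varphi)/(1+\varphi\bar\mu)$ of $J_\varphi$ satisfies $|\no^i\mu'|\leq CK\delta^{1-i}$ on $B_{2\delta}$, for $i\leq2$. After a dilation we can apply Lemma \ref{l:gauge} with $\varepsilon=CK\delta$. We obtain a contact diffeomorphism $\Phi$, supported in $B_\delta$ and fixing $0$, such that the coefficient $\tilde\mu$ of $\tilde J=\Phi^*J_\varphi$ satisfies
\begin{equation}\label{eq:flat}
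|\no^i\tilde\mu|\leq CK\delta^{-1}\rho^{2-i}\quad\hbox{on }B_{2\delta},\qquad i=0,1,2 .
\end{equation}
The map $\Phi$ changes horizontal lengths by a factor $1+o(1)$. Furthermore $\Phi^*\theta=h^2\theta$, where $h=1+o(1)$, $|\Zo h|\leq CK$, and $h=1$ outside $B_\delta$.

Set $\tilde f=h\cdot(f\circ\Phi)$, which equals $f$ outside $B_\delta$. The measure with density $\tilde f^4$ is the pull-back of the one with density $f^4$, and $\cE_{\tilde J}(\tilde f)=\cE_\varphi(f)$ by conformal covariance. Since $K\|f\|_{L^2(B_\delta)}\leq CK\delta\to0$ and $|\mu|\leq CR$ on $B_R$, we also have
\begin{equation}\label{eq:near}
\|\tilde f\|_4=1;\qquad8\|\Zo\tilde f\|_2^2\leq4\pi+CR .
\end{equation}

Let $\gamma=\arg(1+\varphi\bar\mu)$, and let $\chi$ be the dilate of a fixed cut-off function, with $\chi=0$ on $B_\delta$ and $\chi=1$ outside $B_{2\delta}$. On $B_{2R}$ we use for $\tilde J$ the unitary frame
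$$
X=e^{i\chi\gamma}F(\tilde\mu)(\Zo+\tilde\mu\Zob)=\Zo+P,\qquad P=P_1\Zo+P_2\Zob .
$$
It coincides with $Z_\varphi$ outside $B_{2\delta}$. Let $\tilde a=\dv X=\dv P$ and $\tilde b$ be the functions attached to $X$, and define the weight
$$
\lambda=\frac{K\rho}{\delta}\quad\hbox{on }B_{2\delta};\qquad\lambda=1+\frac{K\delta}{\rho}\quad\hbox{on }B_{2R}\setminus B_{2\delta}.
$$
We claim that
\begin{gather}
|P_1|\leq C\rho^2\lambda^2,\qquad|P_2|\leq C\rho\lambda,\qquad|\tilde a|\leq C\lambda\qquad\hbox{on }B_{2R};\label{eq:P}\\
|\tilde b|\leq C\lambda^2\quad\hbox{on }B_{2\delta};\qquad|\tilde b+q|\leq C\quad\hbox{on }B_{2R}\setminus B_{2\delta}.\label{eq:b}
\end{gather}
Outside $B_{2\delta}$ this follows from \eqref{eq:Zphi}, \eqref{eq:ab} and \eqref{eq:t2small}, because $|\mu|+|\varphi|\leq C\rho\lambda$ there. On $B_{2\delta}$, apply \eqref{eq:ab} with the Heisenberg structure as background. For the frame $F(\tilde\mu)(\Zo+\tilde\mu\Zob)$ the quantities $P_1,P_2,\tilde a,\tilde b$ are bounded by multiples of $|\tilde\mu|^2$, $|\tilde\mu|$, $|\no\tilde\mu|$, $|\tilde\mu||T\tilde\mu|$ respectively, so \eqref{eq:flat} gives the required estimates. The phase matters only on $B_{2\delta}\setminus B_\delta$, where $\lambda\geq K$ and $|\no^i(\chi\gamma)|\leq CK\delta^{2-i}$ for $i\leq2$. By \eqref{eq:phase} it preserves the estimates, and the claim follows. We also note that
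\begin{equation}\label{eq:lambda}
\rho\lambda\leq CR;\qquad\int_{B_{2R}}\lambda^4\leq CR^4+CK^4\delta^4|\log\delta|\leq CR^4 .
\end{equation}

\emph{Step 4: the bubble.} Having compact support, $\tilde f$ is not a bubble. By Proposition \ref{p:known} (ii) and (iii) we can write $\tilde f=U+v$, where $U$ is a bubble of center $y$ and scale $r$, and
\begin{equation}\label{eq:stab}
8\|\Zo\tilde f\|_2^2\geq4\pi+\kappa\vartheta^2,\qquad\vartheta:=\|\Zo v\|_2>0 .
\end{equation}
By \eqref{eq:near}, $\|v\|_4^2\leq C\vartheta^2\leq CR$. We take $R$ so small that $\|v\|_4\leq\frac1{100}$.

There is then a universal $C_0$ such that $B_{C_0r}(y)$ carries more than half of $\int\tilde f^4$. The set $\Phi(B_{C_0r}(y)\cap B_R)$ has diameter at most $Cr$, so $r_*\leq Cr$ by the definition of $r_*$. Also, $B_{C_0r}(y)$ must meet $\Phi^{-1}(D(x_*,2r_*))\subseteq B_{Cr_*}$, which carries at least half of $\int\tilde f^4$. Hence $\rho(y)\leq Cr$. Since $\|U\|_4$ is close to $1$, it follows that
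\begin{equation}\label{eq:U}
\frac{c\,r}{(r+\rho)^2}\leq|U|\leq\frac{Cr}{(r+\rho)^2};\qquad|\no^iU|\leq C\rho^{-i}|U|\quad(i=1,2).
\end{equation}
For each fixed $\epsilon>0$, concentration gives $\frac12\leq\|U\|_{L^4(B_\epsilon)}\leq C\epsilon/r$ when $m$ is large. Thus $r\to0$.

\emph{Step 5: the energy estimate.} Put
$$
\Omega=B_{2R}\setminus B_{24\delta};\qquad G=\int_\Omega\tilde f^2;\qquad I=\int_{B_{2R}}\lambda^2U^2 .
$$
We are going to show that, for $R$ small,
\begin{equation}\label{eq:key}
\vartheta^2+mG\leq CI+C_Rr^2 .
\end{equation}
By \eqref{eq:Eframe},
\begin{equation}\label{eq:split}
\cE_{\tilde J}(\tilde f)=8\|\Zo\tilde f\|_2^2+\cD(\tilde f)-\int\tilde b\tilde f^2,
\end{equation}
where, for real $g\in C_c^\infty(B_{2R})$,
$$
\cD(g)=\re\int\big(16\,Pg\,\Zob g+4\tilde a\,g\Zob g\big)+\re\int\big(8|Pg|^2+4\bar{\tilde a}\,gPg\big).
$$
Let $\zeta\in C_c^\infty(B_{2R})$ be equal to $1$ on $B_R$, with $|\no^i\zeta|\leq CR^{-i}$. Then $\tilde f=\zeta U+\zeta v$ and $|\no^i(\zeta U)|\leq C\rho^{-i}|U|$ for $i\leq2$. By the Hardy and Sobolev inequalities and by \eqref{eq:lambda},
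\begin{equation}\label{eq:v}
\|\Zo(\zeta v)\|_2+\|v/\rho\|_2\leq C\vartheta;\qquad\int_{B_{2R}}\lambda^2v^2\leq CR^2\vartheta^2 .
\end{equation}
By \eqref{eq:P}, the polarization of $\cD$ satisfies
$$
|\cD(g,g')|\leq C\int\lambda\big(\rho|\Zo g||\Zo g'|+|g||\Zo g'|+|g'||\Zo g|\big).
$$
Therefore
$$
|\cD(\zeta v)|\leq CR\vartheta^2;\qquad|\cD(\zeta U,\zeta v)|\leq CI^{1/2}\vartheta .
$$
Take now $g=\zeta U$. The second integral in $\cD(g)$ is bounded by $CI$. Since $\tilde a=\dv P$, an integration by parts turns the first one into
$$
4\re\int P_1\big(3|\Zo g|^2-g\,\Zo\Zob g\big)+4\re\int P_2\big(3(\Zob g)^2-g\,\Zob\Zob g\big).
$$
The term with $P_1$ is bounded by $CI$. By \eqref{eq:bubble}, the integrand of the term with $P_2$ vanishes on $B_R$, so by \eqref{eq:U} this term is bounded by $C_Rr^2$. Altogether,
\begin{equation}\label{eq:D}
|\cD(\tilde f)|\leq CI+CI^{1/2}\vartheta+CR\vartheta^2+C_Rr^2 .
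\end{equation}

We turn to the last term of \eqref{eq:split}. Call an index $j$ \emph{far} if $D_j$ does not meet $D(x_*,4\delta)$, a set which contains $B_{2\delta}$. The other balls $D_j$ lie in $D(x_*,12\delta)\subseteq B_{24\delta}$, so the far ones cover $\Omega$. On $B_{24\delta}\setminus B_{2\delta}$ we have $|q|\leq K\leq C\lambda^2$. Hence \eqref{eq:b} gives
$$
-\tilde b\geq\sum_{j\ \mathrm{far}}q_j-C\lambda^2\qquad\hbox{on }B_{2R}.
$$
Summing \eqref{eq:cell} over the far indices, we obtain
\begin{align}
-\int\tilde b\tilde f^2&\geq cmG-CK\delta^2\int_{B_{2R}\setminus B_{2\delta}}|\Zo\tilde f|^2-C\int_{B_{2R}}\lambda^2\tilde f^2\nonumber\\
&\geq cmG-CI-\big(CR^2+o(1)\big)\vartheta^2 .\label{eq:gain}
\end{align}
In the second line we used \eqref{eq:v} and the bound $K\delta^2|\Zo U|^2\leq C\lambda^2U^2$, valid outside $B_{2\delta}$.

It remains to estimate the right-hand side of \eqref{eq:f}. The integral there is at most $G$. Since $|U|\leq Cr\rho^{-2}$ and $\rho^{-2}$ is locally in $L^p$,
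$$
\|f\|_p^2\leq CG+C\|U\|^2_{L^p(B_{24\delta})}+C\|v\|^2_{L^p(B_{24\delta})}\leq CG+Cr^2+o(1)\vartheta^2 .
$$
Combining this with \eqref{eq:f}, \eqref{eq:stab}, \eqref{eq:split}, \eqref{eq:D} and \eqref{eq:gain}, we get
$$
\kappa\vartheta^2+cmG\leq CI+CI^{1/2}\vartheta+\big(CR+o(1)\big)\vartheta^2+C_R(r^2+G).
$$
For $R$ small and $m$ large this implies \eqref{eq:key}.

\emph{Step 6: the logarithmic term.} Let $I_0=\int_\Omega U^2$. The volume of $B_\rho$ is a constant multiple of $\rho^4$, so \eqref{eq:U} gives
\begin{equation}\label{eq:log}
I_0\geq c\,r^2\int_{24(r+\delta)}^{2R}\frac{d\rho}{\rho}=c\,r^2\log\frac{R}{12(r+\delta)} .
\end{equation}
In particular $r^2=o(I_0)$. By the definition of $\lambda$,
$$
I\leq CI_0+CK^2\int_0^\infty\min\Big\{\frac\rho\delta,\frac\delta\rho\Big\}^2\frac{r^2\rho^3}{(r+\rho)^4}\,d\rho\leq CI_0+CK^2\min\{r,\delta\}^2 .
$$
The last term is also $o(I_0)$. Indeed, if $r\leq\sqrt\delta$, then \eqref{eq:log} and \eqref{eq:delta} give $I_0\geq c\,r^2|\log\delta|\geq cmK^2r^2$. If $r>\sqrt\delta$, then $K^2\delta^2\leq K^2\delta\,r^2=o(r^2)$.

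Hence \eqref{eq:key}, together with $U=\tilde f-v$ and \eqref{eq:v}, yields
$$
\vartheta^2+mG\leq CI_0\leq CG+C\int_\Omega v^2\leq CG+CR^2\vartheta^2,
$$
where $C$ depends neither on $R$ nor on $m$. If $R$ was fixed small enough and $m$ is large, this forces $\vartheta=0$, contradicting \eqref{eq:stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
The space $\cJ$ is non-empty, since the symplectic plane bundle $(\xi,d\theta)$ has compatible complex structures. So (i) follows from Theorem \ref{t:2} and Proposition \ref{p:known} (i).

For (ii), it is enough to consider the sets $\{J_\varphi:\|\varphi\|_{C^\alpha}<\epsilon\}$, with $J\in\cJ$ and $\epsilon$ small. By Theorem \ref{t:2}, $\cY$ takes the value $4\pi$ on such a set. Next, define $\varphi_\delta$ by \eqref{eq:phid} with $\bar\psi$ in place of $\psi$. The estimate \eqref{eq:holder} still holds, and $V=q+o(1)$ as $\delta\to0$, but now $\int q_j\leq-\frac m2\delta^4$. For $\delta$ small we thus have $\|\varphi_\delta\|_{C^\alpha}<\epsilon$ and, by \eqref{eq:action},
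$$
\cW(J_{\varphi_\delta},\theta)\leq\cW(J,\theta)-cm .
$$
Since $m$ is arbitrary, $\cY$ is unbounded below on our set. Along a segment of smooth tensors $\varphi$, the horizontal metric and the Webster curvature vary continuously in the uniform norm, and hence $\cY$ is continuous. Our set is convex in $\varphi$, so all the values in $(-\infty,4\pi]$ occur. When $\cY<4\pi$, Proposition \ref{p:known} (i) provides a contact form whose Webster curvature is constant and has the sign of $\cY$.

For (iii), fix a smooth $u>0$ and let $\varphi\to0$ in $C^\alpha$, where we may assume $\frac12<\alpha<1$. By \eqref{eq:exact},
$$
\cE_\varphi(u)-\cE_J(u)=\int_M\Theta_0(x,\varphi)+\int_M\langle\Theta_1(x,\varphi),\nabla\varphi\rangle,
$$
where $\Theta_0,\Theta_1$ are smooth, depend on $u$, and $\Theta_0(x,0)=0$. The first integral tends to zero. The space $C^\alpha(M)$ embeds in the ordinary Sobolev space $H^{1/2}(M)$. So $\Theta_1(\cdot,\varphi)$ is bounded in $H^{1/2}$ while $\nabla\varphi\to0$ in $H^{-1/2}$, and the second integral tends to zero as well. Thus $\cY$ is an infimum of $C^\alpha$-continuous functions, and it is upper semicontinuous. In particular the set $\{\cY<4\pi\}$, which is non-empty by (ii), is $C^\alpha$-open.
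\end{proof}

\begin{thebibliography}{99}

\bibitem{ACMY} C. Afeltra, J.-H. Cheng, A. Malchiodi, P. Yang, \emph{On the variation of the Einstein-Hilbert action in pseudohermitian geometry} (with an appendix by X. Wang), arXiv:2306.07523.

\bibitem{BCG} H. Bahouri, J.-Y. Chemin, I. Gallagher, \emph{Refined Hardy inequalities}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 5 (2006).

\bibitem{BE} G. Bianchi, H. Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991).

\bibitem{Bl} J. Bland, \emph{Contact geometry and CR structures on $S^3$}, Acta Math. 172 (1994).

\bibitem{BrN} H. Bray, A. Neves, \emph{Classification of prime 3-manifolds with Yamabe invariant greater than $\R P^3$}, Ann. of Math. 159 (2004).

\bibitem{BN} H. Brezis, L. Nirenberg, \emph{Positive solutions of nonlinear elliptic equations involving critical Sobolev exponents}, Comm. Pure Appl. Math. 36 (1983).

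\bibitem{CCY} S. Chanillo, H.-L. Chiu, P. Yang, \emph{Embeddability for 3-dimensional Cauchy-Riemann manifolds and CR Yamabe invariants}, Duke Math. J. 161 (2012).

\bibitem{Ch} J.-H. Cheng, \emph{Positive mass theorem and the Yamabe equation on CR manifolds}, arXiv:2606.19801.

\bibitem{CCH} J.-H. Cheng, H.-L. Chiu, P. T. Ho, \emph{Connected sum of CR manifolds with positive CR Yamabe constant}, J. Geom. Anal. 31 (2021).

\bibitem{CMY1} J.-H. Cheng, A. Malchiodi, P. Yang, \emph{A positive mass theorem in three dimensional Cauchy-Riemann geometry}, Adv. Math. 308 (2017).

\bibitem{CMY2} J.-H. Cheng, A. Malchiodi, P. Yang, \emph{On the Sobolev quotient of three-dimensional CR manifolds}, Rev. Mat. Iberoam. 39 (2023).

\bibitem{CM} D. Cioranescu, F. Murat, \emph{Un terme \'etrange venu d'ailleurs}, in Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar, Vol. II, Pitman, 1982.

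\bibitem{D} G. Dietrich, \emph{Contact structures, CR Yamabe invariant, and connected sum}, Trans. Amer. Math. Soc. 374 (2021).

\bibitem{FS} G. B. Folland, E. M. Stein, \emph{Estimates for the $\bar\partial_b$ complex and analysis on the Heisenberg group}, Comm. Pure Appl. Math. 27 (1974).

\bibitem{HV} E. Hebey, M. Vaugon, \emph{The best constant problem in the Sobolev embedding theorem for complete Riemannian manifolds}, Duke Math. J. 79 (1995).

\bibitem{Je} D. Jerison, \emph{The Poincar\'e inequality for vector fields satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem{JL1} D. Jerison, J. M. Lee, \emph{The Yamabe problem on CR manifolds}, J. Differential Geom. 25 (1987).

\bibitem{JL2} D. Jerison, J. M. Lee, \emph{Extremals for the Sobolev inequality on the Heisenberg group and the CR Yamabe problem}, J. Amer. Math. Soc. 1 (1988).

\bibitem{Ko} O. Kobayashi, \emph{Scalar curvature of a metric with unit volume}, Math. Ann. 279 (1987).

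\bibitem{Lee} J. M. Lee, \emph{The Fefferman metric and pseudohermitian invariants}, Trans. Amer. Math. Soc. 296 (1986).

\bibitem{LST} E. Legendre, C. Scarpa, C. W. T{\o}nnesen-Friedman, \emph{The toric CR Yamabe problem}, arXiv:2607.27441.

\bibitem{Li} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The limit case, part 1}, Rev. Mat. Iberoam. 1 (1985).

\bibitem{Loh} J. Lohkamp, \emph{Curvature h-principles}, Ann. of Math. 142 (1995).

\bibitem{Loi} A. Loiudice, \emph{Improved Sobolev inequalities on the Heisenberg group}, Nonlinear Anal. 62 (2005).

\bibitem{NSW} A. Nagel, E. M. Stein, S. Wainger, \emph{Balls and metrics defined by vector fields I: basic properties}, Acta Math. 155 (1985).

\bibitem{Sch} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, in Lecture Notes in Math. 1365, Springer, 1989.

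\bibitem{SY} R. Schoen, S.-T. Yau, \emph{Existence of incompressible minimal surfaces and the topology of three dimensional manifolds with non-negative scalar curvature}, Ann. of Math. 110 (1979).

\bibitem{ST} C. Sung, Y. Takeuchi, \emph{The CR Yamabe constant and inequivalent CR structures}, Pacific J. Math. 335 (2025).

\bibitem{Tak} Y. Takeuchi, \emph{Nonnegativity of the CR Paneitz operator for embeddable CR manifolds}, Duke Math. J. 169 (2020).

\bibitem{TZ} Z. Tang, B. Zhang, \emph{A sharp Sobolev inequality on compact CR manifolds}, arXiv:2609.09841.

\bibitem{Tan} S. Tanno, \emph{Sasakian manifolds with constant $\varphi$-holomorphic sectional curvature}, T\^ohoku Math. J. 21 (1969).

\bibitem{Tr} N. Trudinger, \emph{Remarks concerning the conformal deformation of Riemannian structures on compact manifolds}, Ann. Scuola Norm. Sup. Pisa 22 (1968).

\bibitem{Wu} C.-T. Wu, \emph{Evolution of CR Yamabe constant under the Cartan flow on a CR 3-manifold}, Taiwanese J. Math. 13 (2009).

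\end{thebibliography}

\end{document}
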